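\documentclass[12pt,fleqn,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\sect}[1]{\bigskip\refstepcounter{section}{\bf\thesection. #1}.}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\cm}{\mathbin{\raisebox{-1.6ex}{$-$}}}
\newcommand{\e}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\bf Continued Fractions and Pad\'e Approximants That Converge
to the Wrong Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a function holomorphic on the closed unit disc whose
diagonal Pad\'e approximants converge on an open subdisc, along the
whole sequence, to a different holomorphic function. The convergence is
geometric outside a bounded number of exponentially small discs, so it
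holds at every point outside a set of Hausdorff dimension zero. This
disproves Baker's patchwork conjecture. The same limit appears for
every choice of interpolation points in a prescribed smaller disc. We
deduce that $R_I$- and $R_{II}$-fractions can converge to the wrong
function outside the convex hull of the support of the measure.
\end{abstract}

\bigskip
{\bf Running title}: Convergence to the wrong function

\bigskip
{\it 2020 Mathematics Subject Classification}: Primary 41A21, 30B70.
Secondary 30E10, 33C45.

{\it Key words and phrases}. Continued fractions, $R$-fractions,
multipoint Pad\'e approximants, Baker--Gammel--Wills conjecture,
patchwork conjecture, minimal solutions, Laguerre polynomials.

\vfill\eject

\sect{Introduction}
The convergents of a continued fraction attached to a function
interpolate that function, and one expects them to reproduce it where
it is holomorphic. Ismail and Masson \cite{Is:Ma} developed a theory of
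orthogonality for the fractions
\begin{equation}\label{Rfrac}
\frac{1}{z-c_1}\cm\frac{\lambda_2\,\omega_2(z)}{z-c_2}\cm
\frac{\lambda_3\,\omega_3(z)}{z-c_3}\cm\cdots,
\end{equation}
where $\omega_n(z)$ is $z-a_n$ (type $R_I$) or $(z-a_n)(z-b_n)$ (type
$R_{II}$). The convergents are multipoint Pad\'e approximants, and the
representation theorems of \cite{Is:Ma} assume that they converge to a
Cauchy transform off its singular set. For the $J$-fraction of a
positive measure on an interval this is Markov's theorem. To ask how
much of it survives for complex measures is to ask the basic
convergence question of Pad\'e approximation.

Let $f$ be holomorphic in the unit disc, and choose $2n+1$ points of
the disc, with repetitions allowed. There are polynomials $P$ and
$Q\not\equiv0$ of degree at most $n$ such that $Qf-P$ vanishes at these
points. The quotient $f_n=P/Q$ is unique, and we call it the
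interpolant of order $n$. When all the points are $0$ it is the Pad\'e
approximant $[n/n]$.

If $f$ continues to a single valued function outside a set of capacity
zero, then $[n/n]\to f$ in capacity \cite{Nu}, \cite{Po}. Stahl
\cite{St2} proved the same for functions with branch points, off a cut
of minimal capacity which does not enter the disc of holomorphy. For a
general $f$ the whole sequence need not converge in capacity
\cite{Lu1}, \cite{Ra}, and attention has centered on subsequences.
Baker, Gammel and Wills \cite{Ba:Ga:Wi} conjectured that for $f$
meromorphic in the disc some subsequence converges locally uniformly
away from the poles. Lubinsky \cite{Lu2} disproved this, and Buslaev
\cite{Bu} gave a holomorphic counterexample. In these examples different
approximants are spoiled at different places. This led Baker \cite{Ba}
to his {\it patchwork conjecture}: there are finitely many subsequences
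such that, at each point of the disc which is not a pole, at least one
of them converges to $f$. Another proposal is that some subsequence
converges in capacity. See \cite{St1} and \cite{Lu3} for these problems.

We shall show that there can be a fixed open set on which no choice of
subsequences helps, because the whole sequence converges there to
something else.

\begin{thm}\label{main}
Let $0<r<1$. There are a function $f$ holomorphic on $|x|\le1$, an open
disc $\Delta$ with closure in $r<|x|<1$, a function $\tilde f$
holomorphic on $\Delta$ with $|\tilde f-f|\ge1$, and positive constants
$K,\delta,n_0$ with the following property. Let $n\ge n_0$ and let
$f_n$ be the interpolant of $f$ at any $2n+1$ points of $|x|\le r$.
Then, outside at most $K$ discs of radius $e^{-\delta n}$,
\begin{equation}
|f_n-f|\le e^{-\delta n}\ \text{ on }|x|\le r,\qquad
|f_n-\tilde f|\le e^{-\delta n}\ \text{ on }\Delta.
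\end{equation}
\end{thm}

\begin{cor}\label{patch}
For this $f$ we have $[n/n]\to\tilde f$ in capacity on $\Delta$, and
pointwise on $\Delta\setminus Z$, where $Z$ has Hausdorff dimension
zero. At no point of $\Delta\setminus Z$ does any subsequence converge
to $f$. In particular the patchwork conjecture is false.
\end{cor}
\pf The $n$th exceptional set has capacity $O(e^{-\delta n/K})$. Let
$Z$ consist of the points that lie in infinitely many exceptional sets.
It has dimension zero because $\sum_nKe^{-a\delta n}<\infty$ for every
$a>0$.

\medskip
The version in capacity fails as well, but Corollary \ref{patch} says
much more. A failure of convergence in capacity would still allow
different subsequences to fail in different places. Here one may choose
a new subsequence at each point, or move the interpolation points freely
in $|x|\le r$, and the limit is still wrong almost everywhere in
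$\Delta$.

The mechanism is as follows. We interpolate near $z=\infty$ the sum of
$z-\sqrt{z^2-1}$ and two small functions whose singularities are very
close to $\pm5/4$. Most poles of an interpolant line up along an arc
from $-1$ to $1$, and between this arc and the interval $[-1,1]$ the
interpolant follows the other branch of the square root. The arc is
attracted by the remaining poles. Each small function is a continued
fraction whose successive terms act as Laguerre weights $t^{-N}e^{Nt}$.
While one term is being resolved it holds a number of poles proportional
to $n$, and their center of mass lies well above all the singularities.
This lifts the arc. The effect disappears between consecutive terms, so
we stagger the two fractions in such a way that one of them is always at
work.

In Section 2 we define the function and reduce Theorem \ref{main} to a
statement about it. Section 3 collects some inequalities for Laguerre
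polynomials. In Section 4 a fixed point argument produces a function
which predicts the size of the remainder $Qf-P$. In Section 5 we prove
that the prediction is correct for every large $n$. Section 6 contains
the application to the fractions (\ref{Rfrac}).

The function of Section 4 is of the kind used by Gonchar and Rakhmanov
\cite{Go:Ra}. The idea of transplanting a model problem by a conformal
map comes from the steepest descent method for Riemann--Hilbert problems
\cite{De}. Our Laguerre polynomials are the Pad\'e denominators of the
exponential function, whose zeros were studied by Saff and Varga
\cite{Sa:Va}. No asymptotic theorem from these works is needed.

Throughout, $\e>0$ is a sufficiently small fixed number and
\begin{equation}
L:=\log(1/\e),\qquad \eta:=\e^{5/4}.
\end{equation}
The letter $C$ and the constants implied by $O$ and $\asymp$ are
absolute. They do not depend on $\e$, on $n$ or on the interpolation
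points. Estimates involving $n$ are asserted for $n\ge n_0(\e)$.

\sect{The Function}
For $k\ge0$ set
\begin{equation}
N_k:=2^k,\qquad w_k(t):=(\e e^t)^{N_k},\qquad \kappa_k:=w_k/w_{k-2},
\end{equation}
with $w_{-2}=w_{-1}=1$. For $s=0,1$ consider the continued fraction
\begin{equation}\label{G}
G_s(t):=\frac{\kappa_s(t)}{t^{N_s}}\cm
\frac{\kappa_{s+2}(t)}{t^{N_{s+2}}}\cm
\frac{\kappa_{s+4}(t)}{t^{N_{s+4}}}\cm\cdots.
\end{equation}
Its recurrence relation is
\begin{equation}\label{rec}
X_k=t^{N_k}X_{k-2}-\kappa_kX_{k-4},\qquad k=s,s+2,\dots.
\end{equation}
The numerators $p_k$ and denominators $q_k$ are the solutions with
$p_{s-4}=-1$, $p_{s-2}=0$, $q_{s-4}=0$, $q_{s-2}=1$. They are entire
functions. We also put
\begin{equation}
g_k:=q_kG_s-p_k,\qquad
S_k:=N_s+N_{s+2}+\dots+N_k=\tfrac13(4N_k-N_s).
\end{equation}

\begin{lem}\label{cf}
The fraction (\ref{G}) converges uniformly on $\sqrt\e\le|t|\le100$.
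On this annulus, for $k=s,s+2,\dots$,
\begin{equation}\label{qg}
|q_k|\asymp|t|^{S_k},\qquad |g_{k-2}|\asymp|w_k|\,|t|^{-S_k},\qquad
q_kg_{k-2}-q_{k-2}g_k=w_k.
\end{equation}
\end{lem}
\pf For $k\ge2$ let
\[
\alpha_k:=\kappa_kt^{-N_k-N_{k-2}}=(\e^3e^{3t}t^{-5})^{N_{k-2}}.
\]
For small $\e$ we have $|\alpha_k|\le10^{-N_{k-2}}$ on the annulus.
Worpitzky's theorem \cite{Jo:Th} states that a continued fraction with
partial denominators $1$ and partial numerators of modulus at most $1/4$
converges uniformly, and that its tails have modulus at most $1/2$.
Hence $\theta_k:=\alpha_k/(1-\alpha_{k+2}/(1-\cdots))$ converges and
$|\theta_k|\le2|\alpha_k|$. The tail of (\ref{G}) beginning with
$\kappa_k$ is
\[
T_k=\kappa_kt^{-N_k}/(1-\theta_{k+2}).
\]
We have $g_{k-2}=T_sT_{s+2}\cdots T_k$, since both sides satisfy the
same recurrence with the same initial values. Similarly
$q_k=t^{N_k}q_{k-2}(1-\theta_k')$, where $\theta'_s=0$ and
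$\theta'_k=\alpha_k/(1-\theta'_{k-2})$, so that
$|\theta_k'|\le2|\alpha_k|$. The two estimates follow because
$\sum10^{-N_k}$ converges. The identity follows from (\ref{rec}) by
induction.

\medskip
We use the variables
\begin{equation}
z=\tfrac12(u+1/u),\qquad u=\sigma_s+i\e t,\qquad \sigma_s:=2(-1)^s,
\end{equation}
and write $\zeta_s(t)$ for $z$ as a function of $t$. It is univalent on
$|t|\le100$, where $|\zeta_s'|\le\e$. Define
\begin{equation}
H(z):=\sum_{s=0}^1\frac1{2\pi i}\int_{|t|=\sqrt\e}
\frac{G_s(t)\,\zeta_s'(t)}{z-\zeta_s(t)}\,dt,
\end{equation}
and, taking $|u|>1$,
\begin{equation}\label{F}
F(z):=\frac1u+H(z)=\frac1\pi\int_{-1}^1\frac{\sqrt{1-x^2}}{z-x}\,dx+H(z),
\qquad \tilde F(z):=u+H(z).
\end{equation}
Let $E$ be the union of $[-1,1]$ and the two sets
$\zeta_s(\{|t|\le\sqrt\e\})$. Then $F$ is holomorphic off $E$, it is the
Cauchy transform of a complex measure on $E$, and
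\begin{equation}\label{E}
E\subset\{z:|\Re z|\le2,\ |\Im z|\le\e^{3/2}\}.
\end{equation}
Cauchy's formula for an annulus shows that
\begin{equation}\label{loc}
F(\zeta_s(t))-G_s(t)\ \text{ extends holomorphically to }|t|<100.
\end{equation}

Put
\begin{equation}
D:=\{z:|z-2i\eta|<\eta\},\qquad
D_\infty:=\{z:|z|\ge\e^{-2}\}\cup\{\infty\}.
\end{equation}
By (\ref{E}) both sets lie outside the convex hull of $E$. If $z\in D$
then $|u-i|\le4\eta$, and so $|\tilde F-F|=|u-1/u|\ge1$. Given $2n+1$
points of $D_\infty$, the interpolant of $F$ is $F_n=P/Q$, where $P$ and
$Q\not\equiv0$ have degree at most $n$ and $z^{-n}(QF-P)$ vanishes at
these points.

\begin{thm}\label{zthm}
If $\e$ is small enough there are positive constants $K,\delta,n_0$ such
that for $n\ge n_0$ and any $2n+1$ points of $D_\infty$,
\begin{equation}
|F_n-F|\le e^{-\delta n}\ \text{ on }D_\infty,\qquad
|F_n-\tilde F|\le e^{-\delta n}\ \text{ on }D,
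\end{equation}
outside at most $K$ discs of spherical radius $e^{-\delta n}$.
\end{thm}

The proof occupies the next three sections. We first deduce the main
result from it.

\medskip
\noindent{\bf Proof of Theorem \ref{main}}. Let
$x=(A+\eta/2)/(z+iA)$ with $A>0$. The disc $|x|\le1$ corresponds to
$|z+iA|\ge A+\eta/2$. If $A$ is large this set misses $E$, by (\ref{E}),
and it contains the closure of $D$ in its interior. The disc $|x|\le r$
corresponds to a subset of $|z|\ge A(1/r-1)$, hence of $D_\infty$ when
$A$ is large. Let $f(x)=F(z)$ and $\tilde f(x)=\tilde F(z)$, and let
$\Delta$ be the image of $D$. Multiplication by $(z+iA)^n$ turns the
interpolation problem for $f$ into that for $F$, so $f_n(x)=F_n(z)$. A
M\"obius map is Lipschitz on the sphere, and the theorem follows after
decreasing $\delta$.

\sect{Laguerre Polynomials}
Fix an integer $N\ge2$ and let $W(\tau):=(e^\tau/\tau)^N$. The monic
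polynomials
\begin{equation}\label{rod}
\pi_j(\tau):=\frac{(\tau^jW)^{(j)}}{N^jW}
=\frac{j!}{N^j}L_j^{(-N)}(-N\tau),\qquad 0\le j\le N,
\end{equation}
satisfy the Laguerre recurrence \cite[\S5.1]{Sz}, which here reads
\begin{equation}\label{lag}
\pi_{j+1}=(\tau-\beta_j)\pi_j-\gamma_j\pi_{j-1},\qquad
\beta_j=\frac{N-1-2j}N,\quad \gamma_j=-\frac{j(N-j)}{N^2},
\end{equation}
with $\pi_{-1}=0$. Let $\rho_j$ be the principal part of $\pi_jW$ at
$\tau=0$. By (\ref{rod}) we have $\rho_N=0$, and $\pi_jW$ has no residue
when $j\ge1$. Hence $\rho_j$ satisfies (\ref{lag}) for $1\le j<N$, while
$\rho_1=(\tau-\beta_0)\rho_0-h_0$, where $h_0=N^{N-1}/(N-1)!$ is the
residue of $W$. Put
\[
h_j:=h_0\gamma_1\cdots\gamma_j,\qquad \rho_{-1}:=1,\qquad h_{-1}:=1.
\]
Then $h_N=0$, each $\pi_jW-\rho_j$ is entire, and
\begin{equation}\label{cas}
\pi_j\rho_{j-1}-\pi_{j-1}\rho_j=h_{j-1},\qquad 0\le j\le N.
\end{equation}

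\begin{lem}\label{laglem}
The zeros of $\pi_j$ lie in $|\tau|<3$ and their sum is $j(N-j)/N$. For
$|\tau|\ge3$,
\begin{equation}\label{lagest}
\tfrac74\le|\pi_j/\pi_{j-1}|\le|\tau|+2\quad(1\le j\le N),\qquad
|\pi_j\rho_j|\le|h_j|\quad(0\le j\le N).
\end{equation}
Moreover $e^N\ge|h_0|>|h_1|>\dots>|h_{N-1}|\ge e^{-N}$.
\end{lem}
\pf We have $|\beta_j|\le1$ and $|\gamma_j|\le1/4$ for $0\le j<N$. For
$|\tau|\ge3$ induction in (\ref{lag}) gives
$|\pi_j/\pi_{j-1}-\tau|\le5/4$. This locates the zeros, whose sum is
$\beta_0+\dots+\beta_{j-1}$. Backward induction from $\rho_N=0$ gives
$|\rho_{j+1}|\le|\rho_j|/4$ for $0\le j<N$. Hence, by (\ref{cas}),
\[
|h_j|=|\pi_{j+1}\rho_j-\pi_j\rho_{j+1}|\ge\tfrac32|\pi_j\rho_j|.
\]
The last assertion holds because $h_0\le e^N$ and $|h_{N-1}|=1/h_0$.

\medskip
It is convenient to let the degree vary continuously. Let $\mu_j$ be the
zero counting measure of $\pi_j$, and define $\mu_y$ for real
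$y\in[0,N]$ by linear interpolation between consecutive integers. Its
mass is $y$. By Lemma \ref{laglem}, with $j=\lceil y\rceil$,
\begin{equation}\label{pot}
\int\log|a-\tau|\,d\mu_y(\tau)=\log|\pi_j(a)|+O(1),\qquad 3\le|a|\le21.
\end{equation}
The first moment of $\mu_y$ is real and satisfies
\begin{equation}\label{mom}
\int\tau\,d\mu_y(\tau)\ge\max\{0,\ y(N-y)/N-1\}.
\end{equation}

Let $Y$ be the continuous nonincreasing function on the real line which
equals $j$ at $\log|h_j|$ for $0\le j<N$, equals $N$ at
$\log|h_{N-1}|-1$, is linear between consecutive ones of these points,
and is constant beyond the extreme ones. If $y=Y(\xi)$ and
$j=\lceil y\rceil$, then
\begin{equation}\label{lev}
|h_j|\le e^\xi,\qquad\text{and}\qquad
e^\xi\le|h_{j-1}|\ \text{ if }j\ge1.
\end{equation}
Furthermore
\begin{equation}\label{lev2}
\xi\le N\ \text{ if }y>0,\qquad \xi\ge-N-1\ \text{ if }y<N.
\end{equation}

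\sect{A Comparison Function}
Fix $n$ and $2n+1$ points of $D_\infty$. Let $v_1,\dots,v_{2n+1}$ be the
corresponding values of $u$, so that $\e^{-2}\le|v_l|\le\infty$, and put
\begin{equation}
\Pi(u):=\prod_{l=1}^{2n+1}(1-u/v_l),\qquad m:=\frac{n\log2}{L}.
\end{equation}
For each $s\in\{0,1\}$ there is exactly one $k\equiv s\pmod2$ with
\begin{equation}\label{kchoice}
1/2\le m/N_k<2.
\end{equation}
When $s$ is understood we write $N=N_k$ and $S=S_{k-2}=(N-N_s)/3$, and
the objects of Section 3 are taken with this $N$. Since $n$ is large we
may assume $k\ge4$ and $N\ge L$. Note that $n=O(LN)$.

Let $\Psi$ be the set of functions $\psi$ holomorphic in $|t|<100$ with
$\psi(0)=0$ and $|\psi(t)-t|\le\sqrt\e$. By Rouch\'e's theorem each
$\tau$ with $|\tau|\le3$ has exactly one preimage $\psi^{-1}(\tau)$, and
this is within $\sqrt\e$ of $\tau$. Put
$\psi[t,a]:=(\psi(t)-\psi(a))/(t-a)$. For $|a|\le4$ the maximum
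principle gives $|\psi[t,a]-1|\le2\sqrt\e/96$, so
\begin{equation}\label{dd}
|\log\psi[t,a]|\le\sqrt\e/24,\qquad |t|<100.
\end{equation}
The function
\begin{equation}\label{Phi}
\Phi(t):=\exp\Big\{\frac N2\big(\psi(t)-t-\log\psi[t,0]\big)\Big\}
\end{equation}
is holomorphic and zero free in $|t|<100$, and
$\Phi(t)^2W(t)=W(\psi(t))$.

Suppose that for each $s$ we are given $\psi=\psi_s\in\Psi$ and
$y=y_s\in[0,N]$. Let $\nu_s$ consist of a mass $S$ at $\sigma_s$
together with the image of $\mu_y$ under
$\tau\mapsto\sigma_s+i\e\psi^{-1}(\tau)$. The measure $\nu:=\nu_0+\nu_1$
has mass less than $6m$, and its support is within $4\e$ of
$\{2,-2\}$. Define
\begin{equation}\label{U}
U(u):=(n+1)\log|u|+\frac12\log\left|\frac{\Pi(1/u)}{\Pi(u)}\right|
+\int\log\left|\frac{u-b}{ub-1}\right|d\nu(b).
\end{equation}
Clearly $U(1/u)=-U(u)$. We now choose the parameters so that near each
$\sigma_s$ the function $U$ agrees exactly with a transplanted Laguerre
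potential.

\begin{lem}\label{fix}
One can choose $\psi_0,\psi_1,y_0,y_1$ so that for each $s$ there are
$\Lambda>0$ and a real $\xi$ with
\begin{gather}
U(\sigma_s+i\e t)=\log|\Lambda t^S\Phi(t)|
+\int\log|\psi(t)-\tau|\,d\mu_y(\tau),\quad 10\le|t|\le20,\label{match}\\
y=Y(\xi),\qquad e^{-\xi}=\Lambda^2\e^N,\label{yxi}\\
\log\Lambda=L(m-N/3-y)+O(N).\label{Lam}
\end{gather}
\end{lem}
\pf Take arbitrary parameters, fix $s$, and let $u=\sigma_s+i\e t$. Then
\begin{equation}\label{split}
U=\Re\Xi(t)-(S+y)L+S\log|t|
+\int\log|t-\psi^{-1}(\tau)|\,d\mu_y(\tau),
\end{equation}
where
\begin{align*}
\Xi(t):={}&(n+1)\log u+\frac12\log\frac{\Pi(1/u)}{\Pi(u)}\\
&+\int\log(u-b)\,d\nu_{1-s}(b)-\int\log(ub-1)\,d\nu(b)
\end{align*}
is holomorphic in $|t|<100$. The choice of branches will not matter. The
term containing $\Pi$ has real part $O(n\e^2)$, and the derivative of
$\Xi$ with respect to $u$ is $O(n)$. Therefore
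\begin{equation}\label{Xi}
\Re\Xi(0)=Lm+O(N),\qquad \Xi(t)-\Xi(0)=O(\e LN).
\end{equation}
Put
\[
\Theta(t):=\frac2N\,\Xi(t)+\log\psi[t,0]
-\frac2N\int\log\psi[t,\psi^{-1}(\tau)]\,d\mu_y(\tau),
\]
\[
\log\Lambda:=\frac N2\Re\Theta(0)-(S+y)L,\qquad
\xi:=NL-2\log\Lambda.
\]
By (\ref{dd}) we have $|\Theta-2\Xi/N|\le\sqrt\e/8$. Together with
(\ref{Xi}) and $S=N/3+O(1)$ this gives (\ref{Lam}), and also
\[
|\Theta(t)-\Theta(0)|\le\sqrt\e/4+O(\e L)\le\sqrt\e.
\]
Consequently the rule
\[
(\psi,\,y)\longmapsto\big(t+\Theta(t)-\Theta(0),\ Y(\xi)\big),
\]
applied for $s=0$ and $s=1$ simultaneously, maps the parameter set into
itself. This set is the product of two copies of $\Psi$ and two
intervals. It is convex, and by Montel's theorem it is compact for
locally uniform convergence. The map is continuous, since $\mu_y$
depends continuously on $y$ and $\psi^{-1}$ depends continuously on
$\psi$, uniformly on $|\tau|\le3$. By the Schauder--Tychonoff theorem
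the map has a fixed point.

At a fixed point (\ref{yxi}) holds, and (\ref{Phi}) becomes
\[
\log|\Phi(t)|=\Re\Xi(t)-\frac N2\Re\Theta(0)
-\int\log\left|\frac{\psi(t)-\tau}{t-\psi^{-1}(\tau)}\right|d\mu_y(\tau).
\]
Eliminating $\Re\Xi$ between this and (\ref{split}) gives
(\ref{match}).

\medskip
From now on the parameters are those of Lemma \ref{fix}. The second
inequality of the next lemma is responsible for the wrong limit.

\begin{lem}\label{size}
We have
\begin{align}
&LN/7\le U(\sigma_s+i\e t)\le LN,&&10\le|t|\le20,\label{Usite}\\
&U(u)\le-\e m/300,&&|u-i|\le4\eta,\label{Uneg}\\
&U(u)\ge n+\tfrac12\log|u|,&&|u|\ge\e^{-2}.\label{Upos}
\end{align}
\end{lem}
\pf Let $\theta:=m/N-5/6$, so that $-1/3\le\theta<7/6$, and let
$\theta^*$ be the point of $[0,1]$ nearest to $\theta$. By (\ref{yxi})
and (\ref{Lam}),
\[
\xi=2L(y-\theta N)+O(N).
\]
Thus (\ref{lev2}) gives $y/N\le\theta+C/L$ if $y>0$, and
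$y/N\ge\theta-C/L$ if $y<N$. In all cases
\begin{equation}\label{y}
y/N=\theta^*+O(1/L).
\end{equation}
On $10\le|t|\le20$ formulas (\ref{match}) and (\ref{Lam}) now give
\[
U=\log\Lambda+O(N)=LN(\tfrac12+\theta-\theta^*)+O(N).
\]
The factor in parentheses lies between $1/6$ and $2/3$, which proves
(\ref{Usite}).

There is a power $N$ of $2$ with $0.9\le m/N<1.8$. It satisfies
(\ref{kchoice}), so it is the $N$ belonging to one of the two values of
$s$. For that $s$ we have $1/15\le\theta<29/30$, and (\ref{y}) gives
$1/40\le y/N\le39/40$. By (\ref{mom}) the first moment of $\mu_y$ is at
least $N/50\ge m/90$. For the other $s$ it is nonnegative. Hence
\[
\int\Im b\,d\nu(b)=\e\sum_s\int\Re\psi_s^{-1}(\tau)\,d\mu_{y_s}(\tau)
\ge\e\Big(\frac m{90}-4m\sqrt\e\Big)\ge\frac{\e m}{100}.
\]
For $b=\pm2+O(\e)$ we have
\[
\log\left|\frac{i-b}{ib-1}\right|
=\frac12\log\frac{|b|^2+1-2\Im b}{|b|^2+1+2\Im b}
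=-\frac25\Im b+O(\e^2).
\]
Therefore $U(i)\le-\e m/250+O(n\e^2)$. The gradient of $U$ is $O(n)$ in
$|u-i|\le1/2$, and $n\eta=O(\e^{5/4}Lm)$. This proves (\ref{Uneg}) for
small $\e$.

Finally let $|u|\ge\e^{-2}$. Then $|\Pi(u)|\le(2\e^2|u|)^{2n+1}$ and
$|\Pi(1/u)|\ge2^{-2n-1}$, and the integral in (\ref{U}) is $O(m)$. So
\[
U\ge\tfrac12\log|u|+(n+\tfrac12)(2L-\log4)-Cm,
\]
which implies (\ref{Upos}).

\sect{The Remainders}
Let $F_n=P/Q$. For $a\ge5$ let $\Omega_a$ be the $u$-sphere with the four
open discs
\[
|u-\sigma_s|<a\e,\qquad |1/u-\sigma_s|<a\e,\qquad s=0,1,
\]
removed. We use only $a=5,10,20$. The remainder
\begin{equation}
R(u):=Q(z)\big(1/u+H(z)\big)-P(z)
\end{equation}
is holomorphic on $\Omega_5\setminus\{0,\infty\}$. For $|u|>1$,
\begin{equation}\label{two}
R(u)=QF-P,\qquad R(1/u)=Q\tilde F-P=R(u)+(u-1/u)Q.
\end{equation}
In particular $R\not\equiv0$. We compare $R$ with $e^{-U}$ by means of
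\begin{align}
M(u):={}&|R(u)|\,e^{U(u)}\,|\Pi(u)\Pi(1/u)|^{-1/2}\label{M}\\
={}&\left|\frac{u^{n+1}R(u)}{\Pi(u)}\right|
\exp\int\log\left|\frac{u-b}{ub-1}\right|d\nu(b).\nonumber
\end{align}
The function $u^{n+1}R/\Pi$ is holomorphic at $0$, because
$R=O(u^{-n-1})$ there. It equals $u^{-n}R/\prod_l(1/u-1/v_l)$, so the
interpolation conditions make it holomorphic at $\infty$ and at the
points $v_l$. Thus $M$ is locally the modulus of a holomorphic function
throughout $\Omega_5$.

The following reverse maximum principle is the main step of the proof.

\begin{lem}\label{rev}
We have $\max_{\Omega_{10}}M\le C\max_{\Omega_{20}}M$.
\end{lem}
\pf Fix $s$, let $u=\sigma_s+i\e t$, and put
$M^*(t):=\max\{M(u),M(1/u)\}$. The maximum of $M$ on $\Omega_{10}$ is
attained on the boundary, so it suffices to prove that
\begin{equation}\label{goal}
\max_{|t|=10}M^*\le C\max_{|t|=20}M^*.
\end{equation}
We work on the annulus $10\le|t|\le20$, and call a function there
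{\it regular} if it extends holomorphically to $|t|\le20$. We shall find
two regular functions, the larger of whose moduli is comparable to
$M^*$. Then (\ref{goal}) follows from the maximum principle. We shall
twice use the fact that a $2\times2$ matrix with determinant $1$ and
bounded entries has a bounded inverse.

The function $\Pi(u)\Pi(1/u)$ has no zeros in $|t|<100$. Divide $Q$ and
$R$ by a square root of it, and call the results $Q_1$ and $R_1$. By
(\ref{loc}), both $Q_1$ and $Q_1G_s-R_1$ are regular. Since $U\ge0$ and
$|u-1/u|\asymp1$ on the annulus, (\ref{two}) and (\ref{M}) give
\begin{equation}\label{n1}
M^*\asymp\max\{|Q_1|e^{-U},\ |R_1|e^{U}\}.
\end{equation}

We first replace $G_s$ by the single term with index $k$, where $k$ is
as in (\ref{kchoice}). The functions
\[
V_l:=g_lQ_1-q_lR_1=q_l(Q_1G_s-R_1)-p_lQ_1,\qquad l\equiv s\pmod 2,
\]
are regular and satisfy (\ref{rec}). Put
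\[
Q_2:=V_{k-4}/w_{k-2},\qquad R_2:=-t^{-N}V_k.
\]
Then $Q_2$ is regular. Since $\e^NW(t)=w_kt^{-N}$, so is
\begin{equation}\label{reg}
\e^NW(t)Q_2-R_2=t^{-N}(\kappa_kV_{k-4}+V_k)=V_{k-2}.
\end{equation}
By definition
\[
\begin{pmatrix}t^Se^{-U}Q_2\\ t^{-S}e^{U}R_2\end{pmatrix}
=\begin{pmatrix}
t^Sg_{k-4}/w_{k-2}&-t^Se^{-2U}q_{k-4}/w_{k-2}\\
-t^{-S-N}e^{2U}g_k&t^{-S-N}q_k
\end{pmatrix}
\begin{pmatrix}e^{-U}Q_1\\ e^{U}R_1\end{pmatrix}.
\]
The determinant is $1$, because (\ref{rec}) and (\ref{qg}) give
$q_kg_{k-4}-q_{k-4}g_k=t^Nw_{k-2}$. The diagonal entries are bounded by
(\ref{qg}). Since $N_{k-2}=N/4$ and $N_{k+2}=4N$, the other two entries
have moduli
\[
\exp\{LN/4-2U+O(N)\}\qquad\text{and}\qquad\exp\{2U-4LN+O(N)\}.
\]
Both are at most $1$ by (\ref{Usite}), as $L$ is large. Now let
$j=\lceil y\rceil$. By (\ref{match}) and (\ref{pot}) we have
$|t|^{-S}e^U\asymp|\Lambda\Phi\pi_j(\psi)|$. Thus (\ref{n1}) becomes
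\begin{equation}\label{n2}
M^*\asymp\max\{|Q_3|,|R_3|\},\qquad
Q_3:=\frac{Q_2}{\Lambda\Phi\pi_j(\psi)},\quad
R_3:=\Lambda\Phi\pi_j(\psi)R_2.
\end{equation}

We next use the Laguerre functions. In what follows $\pi_l$ and $\rho_l$
are evaluated at $\psi(t)$, where $9\le|\psi|\le21$. For $l=j-1,j$ put
\[
Z_l:=\e^N\Phi^{-1}\rho_lQ_2-\Phi\pi_lR_2.
\]
Since $\Phi^2W(t)=W(\psi)$,
\[
Z_l=\Phi\pi_l\big(\e^NW(t)Q_2-R_2\big)
-\e^N\Phi^{-1}Q_2\big(\pi_lW(\psi)-\rho_l\big).
\]
This is regular, by (\ref{reg}) and because $\pi_lW-\rho_l$ is entire.
Using $e^{-\xi}=\Lambda^2\e^N$ we find
\[
\begin{pmatrix}\Lambda Z_j\\ Z_{j-1}/(\Lambda\e^Nh_{j-1})\end{pmatrix}
=\begin{pmatrix}
e^{-\xi}\pi_j\rho_j&-1\\
\pi_j\rho_{j-1}/h_{j-1}&-e^{\xi}\pi_{j-1}/(h_{j-1}\pi_j)
\end{pmatrix}
\begin{pmatrix}Q_3\\ R_3\end{pmatrix}.
\]
The determinant is $1$ by (\ref{cas}). The entries are bounded by
(\ref{lagest}) and (\ref{lev}); when $j=0$ the second row is simply
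$(1,0)$. In view of (\ref{n2}), the two functions on the left are the
regular functions we were looking for.

\medskip
We scale $P$ and $Q$ so that $\max_{\Omega_{10}}M=1$.

\begin{lem}\label{min}
Let $B$ be either of the discs $|u-i|\le4\eta$ and $|u|\le\e^2$. There
are $K_0$ and $c>0$, depending only on $\e$, such that for
$0<\varrho<1$ we have $M\ge c\varrho^{K_0}$ on $B$ outside at most $K_0$
discs of radius $\varrho$.
\end{lem}
\pf The interior of $\Omega_{10}$ is connected and contains the compact
sets $\Omega_{20}$ and $B$. On each disc in this interior $M$ is the
modulus of a holomorphic function bounded by $1$. By Lemma \ref{rev},
$M\ge1/C$ somewhere in $\Omega_{20}$. The three circles theorem, applied
along a chain of discs, gives $\max_BM\ge c_1(\e)>0$.

Choose slightly larger concentric discs $B\subset B'\subset B''$ in the
interior of $\Omega_{10}$, and write $M=|\phi|$ on $B''$ with $\phi$
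holomorphic. By Jensen's formula the number of zeros $u_l$ of $\phi$ in
$B'$ is at most some $K_0(\e)$. The function $\phi/\prod(u-u_l)$ has no
zeros in $B'$, it is bounded there by the maximum principle in $B''$,
and its maximum modulus on $B$ is bounded below. By Harnack's inequality
it is at least $c(\e)$ in modulus on $B$. The discs
$|u-u_l|<\varrho$ therefore have the required property.

\medskip
\noindent{\bf Proof of Theorem \ref{zthm}}. Let $|u|>1$ and
$\chi:=R(1/u)/R(u)$. From (\ref{two}) and (\ref{M}),
\begin{equation}\label{err}
\tilde F-F_n=\frac{(u-1/u)\chi}{\chi-1},\qquad
F-F_n=\frac{u-1/u}{\chi-1},\qquad
|\chi|=e^{2U(u)}\frac{M(1/u)}{M(u)}.
\end{equation}
Put $\delta_0:=\e\log2/(300L)$ and $\delta:=\delta_0/(K_0+1)$, and apply
Lemma \ref{min} with $\varrho=e^{-2\delta n}$.

If $z\in D$ then $|u-i|\le4\eta$, and $U(u)\le-\delta_0n$ by
(\ref{Uneg}). Outside the exceptional discs we obtain
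$|\chi|\le c^{-1}e^{-2\delta n}$. Hence
$|\tilde F-F_n|\le e^{-\delta n}$ for large $n$.

If $z\in D_\infty$ then $|1/u|\le\e^2$. Provided $1/u$ is outside the
exceptional discs, (\ref{Upos}) gives
$|1/\chi|\le c^{-1}|u|^{-1}e^{-2\delta n}$. Hence
$|F-F_n|\le e^{-\delta n}$ for large $n$, the case $z=\infty$ following
by continuity.

The map $u\mapsto z$ is Lipschitz on the sphere. For large $n$ the
exceptional discs are therefore mapped into at most $2K_0$ discs of
spherical radius $e^{-\delta n}$. None of the constants depends on the
interpolation points, and the theorem is proved.

\sect{$R_I$- and $R_{II}$-Fractions}
We return to the fractions (\ref{Rfrac}). Their denominators satisfy
\begin{equation}\label{Rrec}
X_n=(z-c_n)X_{n-1}-\lambda_n\omega_n(z)X_{n-2},\qquad n\ge1,
\end{equation}
where $\omega_1:=1$. We denote them by $P_n$, with $P_{-1}=0$ and
$P_0=1$. As in \cite{Is:Ma} we require that $\lambda_n\ne0$ and that
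$P_n$ does not vanish at the zeros of $\omega_{n+1}$.

\begin{thm}\label{Rthm}
Let $F$ be the Cauchy transform (\ref{F}). For each of the types $R_I$
and $R_{II}$ there are a constant $\lambda_1\ne0$ and a fraction
(\ref{Rfrac}), with its interpolation points in $D_\infty$, which
converges to $F/\lambda_1$ on $D_\infty$ and to $\tilde F/\lambda_1$ on
$D$, except on a set of Hausdorff dimension zero.
\end{thm}
\pf Let $X_n$ be the solution of (\ref{Rrec}) with $X_{-1}=1$ and
$X_0=F$. Then $X_n=P_nF-Q_n$, where $Q_n/P_n$ is $\lambda_1$ times the
$n$th convergent. We choose the coefficients and the interpolation
points inductively.

Suppose that $T_n:=X_{n-1}/(\omega_nX_{n-2})$ is not rational and has a
simple zero at $\infty$. This holds for $n=1$, since $F$ has branch
points and $zF(z)\to1/2+O(\e)$. Write $1/T_n=z/\tau_n+\phi_n(z)$, where
$\phi_n$ is meromorphic on $D_\infty$, finite at $\infty$, and not
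constant. Then
\[
\frac{X_n}{X_{n-1}}=z-c_n-\frac{\lambda_n}{T_n}
=\Big(1-\frac{\lambda_n}{\tau_n}\Big)z-c_n-\lambda_n\phi_n(z).
\]
The new points will be distinct, different from the earlier ones, and
neither zeros nor poles of $T_n$. For type $R_I$ choose $a_{n+1}$ with
$\phi_n(a_{n+1})\ne\phi_n(\infty)$, and put $\lambda_n=\tau_n$ and
$c_n=-\tau_n\phi_n(a_{n+1})$. For type $R_{II}$ choose $a_{n+1}$ and
$b_{n+1}$ so that $T_n$ takes different values at them, and likewise
$\phi_n$. The equations $X_n/X_{n-1}=0$ at these two points then
determine $c_n$ and $\lambda_n$, and $\lambda_n\ne0,\tau_n$. Each choice
excludes only countably many points of $D_\infty$. In both cases
$T_{n+1}$ is not rational and has a simple zero at $\infty$, so the
induction continues.

By construction and by (\ref{Rrec}), $X_n$ vanishes at the zeros of
$\omega_2\cdots\omega_{n+1}$. At infinity $X_n$ is $O(z^{-1})$ for type
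$R_I$ and $O(z^{n-1})$ for type $R_{II}$. Thus $z^{-n}X_n$ vanishes at
$2n+1$ points of $D_\infty$, counted with multiplicity. The identity
\[
P_nX_{n-1}-P_{n-1}X_n=\lambda_1\cdots\lambda_n\,\omega_1\cdots\omega_n
\]
shows that $P_n$ does not vanish at the zeros of $\omega_{n+1}$. Hence
$Q_n/P_n$ is an interpolant $F_n$, and the assertion follows from
Theorem \ref{zthm} as in the proof of Corollary \ref{patch}.

\medskip
The convergence hypothesis of \cite{Is:Ma} is therefore a genuine
restriction. It does not follow from the existence of a representing
measure, even if one asks for it only outside the convex hull of the
support and only along a subsequence depending on the point. Nor does
the convergence of an $R$-fraction almost everywhere on an open set
outside that convex hull identify its limit.

\medskip
\noindent{\bf Remark.} The disc $\Delta$ of Theorem \ref{main} is small
and lies close to the unit circle. The theorem does not decide whether
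some subsequence of $[n/n]$ must converge uniformly in some neighborhood
of the origin, nor whether the Baker--Gammel--Wills conjecture holds for
all entire functions.

\end{document}
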